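\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\Plim}{\Pi_{\overline{A}}^{\lim}}
\newcommand{\Pcs}{\Pi_{cs}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Isolated unitary representations not of Arthur type]{Isolated unitary representations of $p$-adic classical groups that are not of Arthur type}
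\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hazeltine, Jiang, Liu, Lo and Zhang conjectured that the unitary dual of a $p$-adic reductive group is obtained from Arthur representations by unitary induction, complementary series and limits. We disprove this for $\Sp_{2n}$ and split $\SO_{2n+1}$ for all $n\geq 38$, over every $p$-adic field. For all $n\geq 198$ we show that the unitary duals of these groups even have isolated points that are not of Arthur type. This disproves a conjecture of Tadi\'c, and shows that no larger supply of complementary series can repair the first conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a non-Archimedean local field of characteristic zero, and let $G$ be the group of $F$-points of a connected reductive group. The description of the unitary dual $\Pi_u(G)$ is a basic open problem of harmonic analysis. The local Arthur packets provide a large subset $\Pi_A(G)$ of it. Further unitary representations arise by unitary parabolic induction, by forming complementary series, and by passing to their limits. Hazeltine, Jiang, Liu, Lo and Zhang assembled these constructions into a set $\Plim(G)\subset\Pi_u(G)$ and made the following conjecture.

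\begin{conj}[{\cite[Conjecture 1.1]{HJLLZ}}]\label{conj HJLLZ}
One has $\Plim(G)=\Pi_u(G)$.
\end{conj}

Let $G_n$ be $\Sp_{2n}(F)$ or split $\SO_{2n+1}(F)$. The main theorem of \cite{HJLLZ} gives an algorithm for the candidate set of $G_n$, and verifies the conjecture for the exceptional group of type $\mathrm{G}_2$, assuming the local Arthur conjecture. The three constructions never produce isolated points of the unitary dual, so Conjecture \ref{conj HJLLZ} is closely tied to an earlier conjecture of Tadi\'c.

\begin{conj}[{part of \cite[Conjecture 1.1]{Tad22}}]\label{conj Tadic}
Every isolated point of $\Pi_u(G_n)$ is of Arthur type and of critical type.
\end{conj}

Our main theorem is that both conjectures are false.

\begin{thm}\label{thm main}\
\begin{enumerate}
\item Conjecture \ref{conj HJLLZ} fails for $\Sp_{2n}(F)$ if $n\geq 28$, and for $\SO_{2n+1}(F)$ if $n\geq 38$. There are explicit counterexamples of corank $8$.
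\item If $n\geq 198$, then $\Pi_u(G_n)$ has an isolated point that is not of Arthur type. It is of bad parity and does not lie in $\Plim(G_n)$.
\item If $n\geq 198$, then $\Pi_u(G_n)$ has an isolated point of good parity that is not of critical type.
\end{enumerate}
\end{thm}

The examples in Part (1) are induced from a ladder representation, and one might hope to absorb them by deforming more general inducing data. Part (2) rules out every repair of this kind. We also answer \cite[Question 4.5(2)]{HJLLZ} in the negative (Corollary \ref{cor question}).

We do not determine $\Pi_u(G_n)$, and the bounds on $n$ are not meant to be sharp. The isolated representations are specified by a minimality property, not by their Langlands data. Like \cite{HJLLZ}, we use Arthur's classification \cite{Art13} freely.

\subsection{Earlier work}
Conjecture \ref{conj HJLLZ} is known for $G_n$ in corank at most $3$ by \cite{Tad23, HJLLZ}, and in corank $4$ by Liu, Lo and Wen \cite{LLW26}. Atobe and M\'inguez \cite{AM25} proved that unitary representations of good parity are of Arthur type. Lo \cite{Lo26} classified the unitary representations of purely bad parity, whose cuspidal support lies on the torus. They are of Arthur type apart from one induced family. Our examples lie over supercuspidal representations with a large reducibility point, and in particular have no Iwahori-fixed vectors. According to \cite[\S 1]{Lo26}, Ciubotaru has announced counterexamples for exceptional groups to a different conjecture, on unitary representations with integral infinitesimal parameter.

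\subsection{The method}
Unitarity does not depend on the cuspidal reducibility point $\alpha$ as long as $\alpha$ exceeds all the exponents (Proposition \ref{prop shift}). Changing $\alpha$ by $\frac12$ exchanges good and bad parity, so Arthur representations give unitary representations of bad parity. To show that some of these are isolated, we expand each representation as a Laurent polynomial in Speh representations. The coefficients are non-negative, and unitarity forces the denominators to be square-free. We then exhibit a finite pattern of denominators which, in a degenerating family of unitary representations, is always inherited by the inducing representation of the smaller classical group. A unitary representation of least corank with this pattern is isolated.

Testing unitarity by inducing with Speh representations is the idea of \cite{AM25}, and our clearing of denominators is close to the ``Arthurization'' of \cite{Lo26}. The expansions are an instance of the Laurent phenomenon for $T$-systems \cite{FZ02, HL10}. The $\bullet$-invariant forms and their relation to ladder representations are due to Barbasch and Ciubotaru \cite{BC15}. That modules over type $B$ Hecke algebras do not see the parameter away from the reducibility point is familiar from \cite{VV11}.

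The paper is organized as follows. In \S\ref{sec prelim} we collect the results that we quote. In \S\ref{sec shift} we vary the reducibility point, and in \S\ref{sec ladder} we prove Theorem \ref{thm main}(1). The Laurent expansions are developed in \S\ref{sec Laurent}, and Parts (2) and (3) are proved in \S\ref{sec isolated}.

\section{Notation and Preliminaries}\label{sec prelim}

Representations are smooth and of finite length. We write $\times$ and $\rtimes$ for normalized parabolic induction, and $\nu=|\det|$. Throughout, $\rho$ is an unramified character of $F^\times$ with $\rho^2=1$, which we usually omit from the notation. If the cuspidal support of a representation consists of characters $\rho\nu^{x_i}$, together with a supercuspidal representation $\sigma$ in the case of $G_n$, we call the $x_i$ its \emph{exponents} and their number its \emph{corank}. For $G_n$ the exponents are defined up to sign.

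\subsection{General linear groups}
Let $\Delta[x,y]$ be the essentially square-integrable representation with exponents $x,x-1,\dots,y$. It is $1$ if $y=x+1$ and $0$ if $y>x+1$. Write $\Delta_{a,t}=\Delta[t+\frac{a-1}2,t-\frac{a-1}2]$ for the segment of length $a$ and center $t$. The unitary Speh representation $u(a,b)$ has Langlands data $\Delta_{a,(1-b)/2},\dots,\Delta_{a,(b-1)/2}$. We put $u(a,b)=1$ if $ab=0$.

\begin{prop}\label{prop GL}\
\begin{enumerate}
\item \textup{(\cite{Tad95, LM14})} If the $\Delta[x_i,y_i]$ are the Langlands data of $u(a,b)\nu^t$, then its class in the Grothendieck ring is $\det(\Delta[x_i,y_j])$. Consequently
\[u(a,b)\nu^{t+\frac12}\cdot u(a,b)\nu^{t-\frac12}=u(a,b+1)\nu^t\cdot u(a,b-1)\nu^t+u(a+1,b)\nu^t\cdot u(a-1,b)\nu^t.\]
\item \textup{(\cite[Theorem 1.1]{Tad14}, \cite{LM16})} A product of representations $u(a_i,b_i)\nu^{t_i}$ with $|t_i|\leq\frac12$ is irreducible, unless both $u(a,b)\nu^{1/2}$ and $u(a,b)\nu^{-1/2}$ occur in it for some $(a,b)$.
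\end{enumerate}
\end{prop}

\subsection{Arthur representations}
For $\sigma$ supercuspidal, let $\alpha\in\frac12\Z_{\geq0}$ be the point at which $\rho\nu^\alpha\rtimes\sigma$ reduces. A representation over $\sigma$ is of \emph{good parity} if its exponents lie in $\alpha+\Z$, and $u(a,b)$ is of good parity if $\frac{a+b}2\in\alpha+\Z$. Discrete series are of good parity. A representation of \emph{critical type} and positive corank has $\alpha$ among its exponents; see \cite[Definition 3.1]{HJLLZ}. The \emph{good parity part} of an irreducible representation is obtained by deleting from its Langlands data the segments that are not of good parity.

\begin{thm}\label{thm Arthur}\
\begin{enumerate}
\item \textup{(\cite[Theorem 1.5.1, Proposition 7.4.1]{Art13})} The Arthur packet $\Pi_\psi$ consists of unitary representations and contains the $L$-packet $\Pi_{\phi_\psi}$.
\item \textup{(\cite{Moe06}, \cite[Theorem 4.3]{HJLLZ})} Let the $u_i$ be unitary Speh representations not of good parity, and let $\pi$ be of Arthur type and good parity. Then $u_1\times\dots\times u_l\rtimes\pi$ is irreducible. Every representation of Arthur type has this form.
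\item \textup{(\cite[Theorem 3.1]{AM25})} The good parity part of an irreducible unitary representation of $G_n$ is of Arthur type.
\item \textup{(\cite[Theorem 4.4]{Ato22b})} Let $\psi$ and $u(a,b)$ be of good parity, and let $\pi\in\Pi_\psi$. The constituents of $u(a,b)\rtimes\pi$ lie in the packet of $\psi\oplus(\rho\otimes S_a\otimes S_b)^{\oplus2}$. If $\psi$ contains $\rho\otimes S_a\otimes S_b$, then $u(a,b)\rtimes\pi$ is irreducible.
\end{enumerate}
\end{thm}

For the last assertion, recall that Atobe writes $u(a,b)\rtimes\pi(\mathcal E)=\bigoplus_{(l,\eta)}\pi(\mathcal E_{(l,\eta)})$. Here $\mathcal E_{(l,\eta)}$ is the extended multi-segment $\mathcal E$ with two adjacent rows of shape $(a,b)$ inserted. Order $\mathcal E$ so that an existing row of this shape is adjacent to the new ones. The non-vanishing criterion (\cite{Ato22a}, \cite[Theorem 4.14]{HJLLZ}) then allows only one value of $(l,\eta)$.

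\subsection{The Fell topology and the candidate set}

\begin{prop}\label{prop top}
Let $\varrho$ be an irreducible representation of a Levi subgroup of $G_n$.
\begin{enumerate}
\item \textup{(\cite{Tad88})} If $\chi_j\to1$ are unramified characters and each $\mathrm{Ind}(\varrho\otimes\chi_j)$ is irreducible and unitary, then every irreducible subquotient of $\mathrm{Ind}\,\varrho$ is unitary.
\item \textup{(\cite{Tad88}, \cite[Theorem 3]{Vog07})} Every non-isolated point of $\Pi_u(G_n)$ is such a subquotient, for some $\varrho$ and some sequence with all $\chi_j\neq1$.
\item \textup{(\cite{Tad09}, \cite[Theorem 3.6]{HJLLZ})} Let $\tau\rtimes\pi$ be irreducible and unitary. Suppose that the cuspidal support of $\pi$ involves only real twists of self-dual representations, and that of $\tau$ involves none. Then $\pi$ is unitary.
\end{enumerate}
\end{prop}

\begin{defn}\label{def cs}
Let $\Pcs(G_n)$ be the set of irreducible subquotients of the representations
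\[I(z)=u_1\nu^{z_1}\times\dots\times u_l\nu^{z_l}\rtimes\pi_A,\qquad l\geq0.\]
Here the $u_i$ are unitary Speh representations, $\pi_A$ is of Arthur type, and $z\in\R^l$ lies in the closure of the set of $y\in\R^l$ for which $I(y)$ is irreducible and unitary.
\end{defn}

By \cite[Definition 5.1, Theorem 5.2]{HJLLZ}, the set $\Plim(G_n)$ and its variant $\Pi_{\overline A}^{\lim'}(G_n)$ are contained in $\Pcs(G_n)$. We will construct unitary representations outside $\Pcs(G_n)$.

\section{Varying the Reducibility Point}\label{sec shift}

\subsection{Graded Hecke algebras}
Let $W_r$ be the Weyl group of type $B_r$, with simple reflections $s_1,\dots,s_r$ and longest element $w_0=-1$. For $c>0$, let $\HH_r(c)$ be generated by $\C[W_r]$ and $\C[x_1,\dots,x_r]$, subject to
\[s_if-s_i(f)s_i=\frac{f-s_i(f)}{x_i-x_{i+1}}\quad(i<r),\qquad s_rf-s_r(f)s_r=c\,\frac{f-s_r(f)}{x_r}.\]
Omitting $s_r$ gives the subalgebra $\HH_r^A$ of type $A$. We consider finite-dimensional modules with real weights, and call the coordinates of the weights \emph{exponents}.

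Let $\bullet$ be the conjugate-linear anti-involution fixing all $s_i$ and $x_i$. The usual star operation is $h^*=w_0h^\bullet w_0$. So the $*$-invariant Hermitian forms are the forms $B(w_0\,\cdot,\cdot)$ with $B$ Hermitian and $\bullet$-invariant. A module is \emph{unitary} if one of them is positive definite.

Let $\mathbb F_q$ be the residue field of $F$, and let $\kappa\geq0$ and $m\geq\kappa(\kappa+1)$. Choose a semisimple element $s$ in the dual of the finite group $G_m(\mathbb F_q)$ whose eigenvalues other than $1$ are the roots of one irreducible self-reciprocal polynomial of degree $2(m-\kappa(\kappa+1))$. If $m=\kappa(\kappa+1)$, take $s=1$. The Lusztig series of $s$ contains a cuspidal representation, attached to the cuspidal unipotent representation in rank $\kappa(\kappa+1)$. Inflating it to the hyperspecial subgroup and inducing compactly gives an irreducible supercuspidal representation $\sigma=\sigma_{\kappa,m}$ of $G_m$.

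\begin{thm}\label{thm Hecke}
For a suitable $\rho$, the reducibility point of $\sigma_{\kappa,m}$ is $\alpha=\kappa+1$ in the symplectic case and $\alpha=\kappa+\frac12$ in the orthogonal case. The category of representations of $G_{m+r}$ over $\sigma_{\kappa,m}$ with real exponents is equivalent to the category of $\HH_r(\alpha)$-modules with real weights. The equivalences commute with parabolic induction, and an irreducible representation is unitary if and only if its module is.
\end{thm}

This is a combination of known results. By \cite{Mor93, Mor99}, the Bernstein block has a level zero type whose Hecke algebra is of type $\widetilde C_r$. Its parameters are $q^{2\kappa+1},q,\dots,q,q^e$, where $e=1$ in the symplectic case and $e=0$ in the orthogonal case (\cite[Theorem 8.6]{Lus84}; see also \cite{LS20}). Lusztig's reduction \cite{Lus89} leads to $\HH_r(\frac{2\kappa+1+e}2)$. Both steps commute with induction \cite{BK98, BM93}. The first preserves unitarity because level zero types are rigid \cite{Ciu18}, and the second does by \cite{BM93, BC13}.

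\subsection{Independence of the parameter}

\begin{prop}\label{prop shift}
Let $c,c'>0$. The categories of $\HH_r(c)$-modules and of $\HH_r(c')$-modules whose exponents have absolute value less than $\min(c,c')$ are isomorphic. The isomorphisms commute with induction from $\HH^A_j\otimes\HH_{r-j}$ and preserve unitarity.
\end{prop}

\begin{proof}
In the faithful representation of $\HH_r(c)$ on $\C[x_1,\dots,x_r]$, the generator $s_r$ acts by $f\mapsto f+(c-x_r)\frac{f-s_r(f)}{x_r}$. The action of $\HH_r^A$ does not depend on $c$. Hence the two algebras become equal once the central element $\prod_i(c^2-x_i^2)(c'^2-x_i^2)$ is inverted, and the generator $s_r'$ of $\HH_r(c')$ is given by
\[s_r'-1=\frac{c'-x_r}{c-x_r}(s_r-1).\]
This identifies the parabolic subalgebras as well, which proves all but the last claim.

Let $B$ be a non-degenerate $\bullet$-invariant Hermitian form for $\HH_r(c)$. The operator $g=\prod_i\frac{c-x_i}{c'-x_i}$ is invertible, self-adjoint, and commutes with $\HH_r^A$. Moreover,
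\[g(s_r'-1)=\prod_{i<r}\frac{c-x_i}{c'-x_i}\cdot(s_r-1)\]
is a product of commuting self-adjoint operators. So $B(g\,\cdot,\cdot)$ is $\bullet$-invariant for $\HH_r(c')$. The corresponding $*$-invariant form is non-degenerate and depends continuously on $c'$. Its signature is therefore constant between $c$ and $c'$.
\end{proof}

\section{A Counterexample of Corank Eight}\label{sec ladder}

An irreducible $\HH_r^A$-module $V$ with real weights has a non-degenerate $\bullet$-invariant Hermitian form $B_V$, unique up to a real scalar. For a ladder representation $B_V$ is definite, as one sees from Young's orthogonal form. See \cite{BC15} for both facts.

\begin{lemma}\label{lem bullet}
Let $V$ be an irreducible $\HH_r^A$-module with exponents in $(\frac12,c)$. Then $I(V)=\HH_r(c)\otimes_{\HH^A_r}V$ is irreducible. It is unitary if and only if $B_V$ is definite.
\end{lemma}

\begin{proof}
The subspace $V\subset I(V)$ is the sum of the generalized weight spaces whose coordinates are all positive. Let $p$ be the projection onto $V$ along the others; it is $\HH_r^A$-linear. The intertwiners $s_i(x_i-x_{i+1})-1$ and $s_rx_r-c$ have squares $1-(x_i-x_{i+1})^2$ and $c^2-x_r^2$. They are thus invertible when used to exchange coordinates of opposite signs, or to change the sign of the last coordinate. So every non-zero submodule meets $V$, and $I(V)$ is irreducible. Its $*$-invariant form is
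\[\langle w\otimes v,w'\otimes v'\rangle=B_V\big(p(w'^{-1}w_0w\otimes v),v'\big),\qquad w,w'\in W_r.\]

Replace $(V,c)$ by $(V\nu^t,c+2t)$ with $t\geq0$. The hypothesis persists, so the signature of the form is independent of $t$. Let $J$ be the $\HH_1(2)$-module induced from $x=1$. It has basis $1,s$, with $x\cdot1=1$ and $x\cdot s=4-s$. Using the sign changes as coset representatives, identify the space $I(V)$ with $J^{\otimes r}\otimes V$.

As $t\to\infty$, the operator $x_i/t$ tends to $x$ acting on the $i$-th copy of $J$. So $p$ tends to the tensor power of the spectral projection $1\mapsto1$, $s\mapsto2$ of $J$. The form therefore tends to $\left(\begin{smallmatrix}2&1\\1&2\end{smallmatrix}\right)^{\otimes r}\otimes B_V$. This limit is non-degenerate, and it is definite exactly when $B_V$ is.
\end{proof}

\begin{thm}\label{thm ladder}
Let $\sigma=\sigma_{\kappa,m}$, and let $\tau$ be the ladder representation with Langlands data $\Delta[1,0]$, $\Delta[3,1]$, $\Delta[4,2]$. If $\frac12<t<\alpha-4$ and $2t\notin\Z$, then $\pi=\tau\nu^t\rtimes\sigma$ is irreducible and unitary, and $\pi\notin\Pcs(G_{m+8})$.
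\end{thm}

\begin{proof}
The first assertion follows from Theorem \ref{thm Hecke} and Lemma \ref{lem bullet}. Suppose that $\pi$ is a subquotient of $I(z)$ as in Definition \ref{def cs}. The exponents of Arthur representations lie in $\frac12\Z$, so $\pi_A=\sigma$. The exponents of each $u_i\nu^{z_i}$ are consecutive and of absolute value greater than $\frac12$, so they have one sign. Changing the signs of some coordinates of $z$, we may assume that they are positive.

Take $y$ near $z$ with $I(y)$ irreducible and unitary. By Lemma \ref{lem bullet}, the form of $V=u_1\nu^{y_1}\times\dots\times u_l\nu^{y_l}$ is definite, say positive. Let $v$ be a unit vector of weight $\lambda$. The relation $s_ix_i-x_{i+1}s_i=1$ gives $(\lambda_i-\lambda_{i+1})B_V(s_iv,v)=1$. Hence $|\lambda_i-\lambda_{i+1}|\geq1$.

All shuffles of weights of the factors are weights of $V$. So exponents of different factors differ by at least $1$. Letting $y\to z$, we find that the $u_i\nu^{z_i}$ have pairwise disjoint sets of exponents.

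The exponents $t,\dots,t+4$ of $\tau\nu^t$ have multiplicities $1,2,2,2,1$. The largest and smallest exponents of a Speh representation have multiplicity one. So the factor containing $t+2$ contains all the exponents, and $l=1$. By Lemma \ref{lem bullet}, $\pi=u_1\nu^{z_1}\rtimes\sigma$. Comparing the positive weight spaces gives $\tau\nu^t\cong u_1\nu^{z_1}$. This is false, since the segments of $\tau$ have different lengths.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}(1)]
We need $\alpha>\frac92$. Take $\kappa=4$ and $m\geq20$ in the symplectic case, and $\kappa=5$ and $m\geq30$ in the orthogonal case.
\end{proof}

\section{Laurent Expansions}\label{sec Laurent}

Fix $\Lambda\in\{\Z,\frac12+\Z\}$. In each of the two series of groups choose some $\sigma_{8,m}$, so that $\alpha=9$ for one and $\alpha=\frac{17}2$ for the other. Exactly one of these lies in $\Lambda$. We call that choice the \emph{good model} and the other the \emph{bad model}.

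A representation is \emph{small} if its exponents lie in $\Lambda\cap(-8,8)$. By Theorem \ref{thm Hecke} and Proposition \ref{prop shift}, the representations with exponents in $(-\frac{17}2,\frac{17}2)$ are the same in the two models, compatibly with induction and unitarity. We identify them. Unless stated otherwise, we work in the bad model.

\subsection{Two polynomial rings}
Let $\CR$ be the Grothendieck ring of representations of general linear groups with exponents in $\Lambda$. It is a polynomial ring in the segments. Let $\CM$ be the Grothendieck group of representations over $\sigma$ with exponents in $\Lambda$.

The only discrete series in $\CM$ is $\sigma$. By Theorem \ref{thm Arthur}(2), the irreducible tempered representations in $\CM$ are the $\Delta_{a_1,0}\times\dots\times\Delta_{a_l,0}\rtimes\sigma$. Since the standard modules form a basis, the map $\tau\mapsto\bar\tau=[\tau\rtimes\sigma]$ identifies $\CM$ with the polynomial ring $\CR/(\Delta_{a,t}-\Delta_{a,-t})$. We have $[\tau\rtimes\pi]=\bar\tau\,[\pi]$.

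Grade both rings by $\deg\Delta_{a,t}=at^2$. By \cite[Chapter XI]{BW00}, the part of highest degree of an irreducible class is its standard module. We call this its \emph{leading part}.

Call $(a,b)\in\Z_{\geq1}^2$ a \emph{site} if $\frac{a+b}2\in\Lambda$, and a \emph{face} otherwise. For a site $v=(a,b)$ and a face $f=(a,b)$, put
\[X_v=u(a,b),\qquad Y_f^\pm=u(a,b)\nu^{\pm1/2}.\]
We set $X_{a,b}=1$ if $ab=0$. The elements $Y_f^\pm$ have the same image $Y_f$ in $\CM$. By Proposition \ref{prop GL}(1),
\begin{align}
Y_{a,b}^+Y_{a,b}^-&=X_{a,b+1}X_{a,b-1}+X_{a+1,b}X_{a-1,b},\label{eq face}\\
X_{a,b}\cdot u(a,b)\nu&=Y^+_{a,b+1}Y^+_{a,b-1}+Y^+_{a+1,b}Y^+_{a-1,b},\label{eq site}\\
Y^\pm_{a,b}&=X_{a,b-1}\,\Delta_{a,\pm b/2}+(\text{a polynomial in segments with }|t|<b/2).\label{eq tri}
\end{align}
Write $P_f+Q_f$ for the right side of \eqref{eq face}; the order of the two summands is fixed in \S\ref{sec isolated}.

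For $f=(a,b)$ and $k\in\Z$, let $Y_f^{[k]}$ be $(Y_f^+)^{|k|}$ if $(-1)^ak\geq0$, and $(Y_f^-)^{|k|}$ otherwise. A \emph{monomial} is a finite product
\[\prod_vX_v^{n_v}\prod_fY_f^{[k_f]}\ \ (k_f\in\Z)\ \text{ for }\CR,\qquad \prod_vX_v^{n_v}\prod_fY_f^{k_f}\ \ (k_f\in\{0,1\})\ \text{ for }\CM,\]
with $n_v\in\Z$. We write $n_v(T)$ and $k_f(T)$ for the powers in a monomial $T$.

\begin{lemma}\label{lem basis}
The monomials form $\Z$-bases of $\CR[X_v^{-1}]$ and $\CM[X_v^{-1}]$, where all $X_v$ are inverted. Distinct monomials have distinct leading parts. A monomial with all $n_v\geq0$ is the class of an irreducible representation. The class of any representation has non-negative coefficients.
\end{lemma}

\begin{proof}
We have $\Delta_{a,0}=X_{a,1}$. By \eqref{eq tri} and induction on $|t|$, every segment is a polynomial in the $Y_f^\pm$ and $X_v^{\pm1}$. By \eqref{eq face}, the monomials span.

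In the leading part of a monomial of $\CR$, the powers of $\Delta_{a,b/2}$ and $\Delta_{a,-b/2}$ differ by $(-1)^ak_{a,b}$. For $\CM$, the power of $\Delta_{a,b/2}$ is congruent to $k_{a,b}$ modulo $2$. The leading parts of the $X_v$ are multiplicatively independent. So the leading part determines the monomial, and the monomials are linearly independent.

Irreducibility in $\CR$ is Proposition \ref{prop GL}(2). In $\CM$ it can be deduced from \cite{Ato22b, BS25}, but here is a direct argument, by induction on $\sum k_f$. The base case is Theorem \ref{thm Arthur}(2). Let $D$ be a monomial with all $n_v\geq0$ and $k_f(D)=0$. By induction, $Y_f^2D=P_fD+Q_fD$ has length two. If $Y_fD$ were reducible, with a constituent $\pi_1$, then $Y_f[\pi_1]$ would equal $P_fD$ or $Q_fD$. Then $(P_f+Q_f)[\pi_1]$ would be a monomial. This is impossible, because $P_f+Q_f$ is not a unit of $\Z[X_v^{\pm1}]$.

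Finally, multiply the class of a representation by a product of $X_v$'s that clears its denominators. The coefficients become Jordan--H\"older multiplicities.
\end{proof}

The monomials occurring in the class of a representation are called its \emph{terms}. The induction with \eqref{eq tri} also shows that only small $X_v$ occur in the denominators of a small representation.

\subsection{Flips}
Let $z=(a,b)$ be a site with $a,b\geq2$. Its four \emph{faces} are $z\pm(1,0)$ and $z\pm(0,1)$. Its four \emph{neighbors} are the sites $z+(\pm1,\pm1)$. Each neighbor is adjacent to two of the four faces.

\begin{defn}
To \emph{shift} a monomial by $j\in\Z$ at $z$, add $j$ to $k_f$ for the four faces of $z$, modulo $2$ in the case of $\CM$. Then, for each neighbor $w$, with $f,f'$ the two faces of $z$ adjacent to $w$, adjust $n_w$ so that $2n_w+|k_f|+|k_{f'}|$ keeps its value. All other powers are unchanged. A \emph{flip} is a shift by an odd integer.
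\end{defn}

\begin{lemma}\label{lem flip}
Let $\Xi$ be the class of a representation in $\CR$ or $\CM$. Let $T$ be a term of $\Xi$ such that $n_z(T)$ is negative and is minimal among the terms of $\Xi$. Then some flip of $T$ at $z$ is a term of $\Xi$.
\end{lemma}

\begin{proof}
Let $f_0=z+(0,1)$ and $f_1=z-(0,1)$, and let $f_2,f_3$ be the other faces of $z$. Put $x_z=0$, and let the other $x_v$ be independent indeterminates. Let $g_f$ be the value of $P_f+Q_f$ at $X_v=x_v$. For a face $f$ of $z$ we have $g_f=x_wx_{w'}$, where $w,w'$ are the neighbors of $z$ adjacent to $f$. In particular $g_{f_0}g_{f_1}=g_{f_2}g_{f_3}$.

Choose $y_f^\pm$ with
\[y_f^+y_f^-=g_f,\qquad y^+_{f_0}y^+_{f_1}=-y^+_{f_2}y^+_{f_3}.\]
For $\CR$, let the $y_f^+$ with $f\neq f_0$ be further indeterminates. For $\CM$, let $y_f^+=y_f^-$ be a square root of $g_f$.

We claim that there is a ring homomorphism $\theta$ with $\theta(X_v)=x_v$ and $\theta(Y_f^\pm)=y_f^\pm$. Put $\theta(\Delta_{a,0})=x_{a,1}$. Suppose that $\theta$ is defined on the segments with $|t|<b/2$, and has the required values on $X_{a',b'}$ for $b'\leq b$ and on $Y^\pm_{a',b'}$ for $b'<b$. For each face $f=(a,b)$ we must choose $\xi^\pm=\theta(\Delta_{a,\pm b/2})$.
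\begin{itemize}
\item Let $f\neq f_0$. Then $x_{a,b-1}\neq0$, so by \eqref{eq tri} we can choose $\xi^\pm$ with $\theta(Y_f^\pm)=y_f^\pm$. By \eqref{eq face}, $\theta(X_{a,b+1})=x_{a,b+1}$.
\item Let $f=f_0$. Then \eqref{eq site} and \eqref{eq face} give $\theta(Y_f^\pm)=y_f^\pm$ for any $\xi^\pm$. The segments $\Delta_{a,\pm b/2}$ are the two diagonal corner entries of the determinant $X_{a,b+1}$, with cofactors $Y_f^\mp$. Taking $\xi^+=\xi^-=\xi$, we get $\theta(X_{a,b+1})=(y_f^++y_f^-)\xi+\text{const}$. As $y_f^++y_f^-\neq0$, we can solve for $\xi$.
\end{itemize}
In the case of $\CM$ we get $\xi^+=\xi^-$ at every step, so $\theta$ factors through $\CM$. This proves the claim.

The images under $\theta$ of the monomials with $n_z=0$ and $k_{f_0}=0$ are linearly independent over $\mathbb Q$. This is clear for $\CR$. For $\CM$ it holds because the $g_f$ with $f\neq f_0$ are independent modulo squares. Indeed $g_{f_1},g_{f_2},g_{f_3}$ are, and the others are distinct irreducible binomials.

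For a face $f=(a',b')$ of $z$, put $\eta_f=(y_f^+/\sqrt{x_w}\sqrt{x_{w'}})^{(-1)^{a'}}$. Then $\theta(Y_f^{[k]})=(\sqrt{x_w}\sqrt{x_{w'}})^{|k|}\eta_f^k$, and the product of the four $\eta_f$ is $-1$. So a shift by $j$ at $z$ multiplies the image of a monomial with $n_z=0$ by $(-1)^j$.

Now let $d=-n_z(T)>0$ and expand the identity $\theta(X_z^d\,\Xi)=0$. It shows that the sum over $j$ of $(-1)^j$ times the coefficient in $\Xi$ of the shift of $T$ by $j$ is zero. The coefficients are non-negative, so an odd shift occurs.
\end{proof}

\subsection{Denominators of unitary representations}

\begin{prop}\label{prop denominators}
Let $\pi$ be small, irreducible and unitary. Let $z=(a,b)$ be a site with $a,b\geq2$ and $a+b<18$. Then $n_z(D)\geq-1$ for every term $D$ of $\pi$.
\end{prop}

\begin{proof}
Clear the denominators of $\pi$ by $X_z^{N+1}U$, where $N\geq0$ and $U$ is a product of small $X_v$ with $v\neq z$. By Lemma \ref{lem basis}, $X_z^{N+1}UD$ is the class of a constituent of $X_z^N\rtimes\pi_1$, for some constituent $\pi_1$ of $X_z\times U\rtimes\pi$.

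Pass to the good model. There $\pi$ is of Arthur type by Theorem \ref{thm Arthur}(3). By Theorem \ref{thm Arthur}(4), $\pi_1$ lies in a packet whose parameter contains $\rho\otimes S_a\otimes S_b$, and so $X_z^N\rtimes\pi_1$ is irreducible.

It follows that $[\pi_1]=X_zUD$ has a single term. By Lemma \ref{lem flip}, the power of $X_z$ in it is not negative.
\end{proof}

\section{Isolated Representations}\label{sec isolated}

\subsection{Frustrated representations}
Let $a_0=5$ if $\Lambda=\Z$, and $a_0=6$ otherwise. Then $o=(a_0,5)$ is a site. Let $\sW$ consist of the four sites $o\pm(2,0)$ and $o\pm(0,2)$. Let $\sV$ be the set of their twelve neighbors, and $\sE$ the set of their sixteen faces. We regard $f\in\sE$ as an edge joining the two sites of $\sV$ adjacent to it. The resulting graph is connected, and the faces of $o$ form its central square.

\begin{center}
\begin{tikzpicture}[scale=.45]
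\foreach \x/\y in {2/0,-2/0,0/2,0/-2}{
\draw (\x-1,\y-1) rectangle (\x+1,\y+1);
\draw (\x,\y) circle (.16);
\foreach \i in {-1,1}{\foreach \j in {-1,1}{\fill (\x+\i,\y+\j) circle (.16);}}}
\node at (0,0) {$o$};
\node[right] at (4.5,0) {solid: $\sV$, \ hollow: $\sW$, \ edges: $\sE$};
\end{tikzpicture}
\end{center}

Proposition \ref{prop denominators} applies to every site of $\sV\cup\sW$. For a monomial and a site $w\in\sW\cup\{o\}$, put
\[h_w=2n_w+\sum_{f\text{ a face of }w}|k_f|.\]
A flip at a site of $\sV$ preserves these five numbers, and it preserves $n_v$ for all $v\in\sV$.

\begin{defn}\label{def frustrated}
A monomial of $\CM$ is \emph{frustrated} if
\begin{equation}\label{eq frustrated}
n_v=-1\ \ (v\in\sV),\qquad h_w\leq2\ \ (w\in\sW),\qquad h_o\text{ is odd}.
\end{equation}
A small irreducible representation is \emph{frustrated} if it has a frustrated term.
\end{defn}

\begin{lemma}\label{lem exists}
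There is a frustrated unitary representation of corank $21a_0\leq126$.
\end{lemma}

\begin{proof}
Let $S$ be the set of faces
\[(a_0\pm1,b)\ \ (b=1,3,5,7,9),\qquad(a_0\pm3,b)\ \ (b=1,3,5,7),\qquad(a_0,2),\ (a_0,4).\]
Let $\pi_0$ be the Langlands quotient with segments $\Delta_{a,b/2}$ for $(a,b)\in S$ and tempered part $\Delta_{a_0,0}\rtimes\sigma$. It has corank $21a_0$. Its exponents are at most $\frac{a_0+9}2<8$, so it is small.

In the good model its $L$-parameter is $\phi_\psi$, where $\psi$ is the sum of $\phi_\sigma\otimes S_1$ and
\[\rho\otimes\big((S_{a_0-1}\oplus S_{a_0+1})\otimes S_{10}\ \oplus\ (S_{a_0-3}\oplus S_{a_0+3})\otimes S_8\ \oplus\ S_{a_0}\otimes(S_1\oplus S_5)\big).\]
So $\pi_0$ is unitary by Theorem \ref{thm Arthur}(1).

The leading part of $Y_{a,b}/X_{a,b-1}$ is $\Delta_{a,b/2}$. Hence
\[D_0=X_{a_0,1}\prod_{(a,b)\in S}\frac{Y_{a,b}}{X_{a,b-1}}\]
has the same leading part as $\pi_0$. By Lemma \ref{lem basis}, it is a term of $\pi_0$.

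We have $n_v(D_0)=-1$ for all $v\in\sV$. The site $(a_0,3)$ has $n=-1$ and four faces in $S$. The other three sites of $\sW$ have $n=0$ and two faces in $S$. The site $o$ has $n=0$ and three faces in $S$. So $D_0$ is frustrated.
\end{proof}

\subsection{Frustration is inherited}

\begin{prop}\label{prop key}
Let $\tau$ be a small representation of a general linear group, and let $\pi'$ be small, irreducible and unitary. Suppose that all irreducible subquotients of $\tau\rtimes\pi'$ are unitary and that one of them is frustrated. Then $\pi'$ is frustrated.
\end{prop}

\begin{proof}
Put $\Xi=\bar\tau\,[\pi']$. By Lemma \ref{lem basis} and Proposition \ref{prop denominators}, $\Xi$ has a frustrated term, and all its terms have $n_z\geq-1$ for $z\in\sV\cup\sW$. By Lemma \ref{lem flip}, the flip at such a $z$ of a term with $n_z=-1$ is again a term.

A \emph{pair} $(T,D)$ consists of a term $T$ of $\tau$ and a term $D$ of $\pi'$. For a pair, put
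\[n_z=n_z(T)+n_z(D),\qquad e_f=|k_f(T)|+k_f(D),\qquad h_w=h_w(T)+h_w(D).\]
Then
\begin{equation}\label{eq product}
\bar TD=\prod_zX_z^{n_z}\prod_fY_f^{\,e_f\bmod2}\prod_f(P_f+Q_f)^{\lfloor e_f/2\rfloor}.
\end{equation}
By positivity, the terms of $\Xi$ are exactly the monomials obtained from some pair by choosing $P_f$ or $Q_f$ in each factor of the last product. We can always choose the summand not involving a given $X_z$. Hence every pair satisfies
\begin{equation}\label{eq bound}
n_z\geq-1\qquad(z\in\sV\cup\sW).
\end{equation}

Let $P_f$ be the summand whose sites have first coordinate congruent to $a_0$ modulo $2$. Choosing $P_f$ changes none of the quantities in \eqref{eq frustrated}. For $f\in\sE$, choosing $Q_f$ raises $n_v$ at both ends of $f$, and lowers $h_w$ by $2$ if $f$ is a face of $w$.

Call a pair \emph{frustrated} if it satisfies \eqref{eq frustrated}. Take a pair that produces a frustrated term of $\Xi$. By \eqref{eq bound}, no $Q_f$ with $f\in\sE$ was chosen, and the pair has $n_v=-1$ on $\sV$. So frustrated pairs exist.

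\smallskip
\emph{Step 1. Every frustrated pair has $e_f\leq1$ for all $f\in\sE$.}

Let $w\in\sW$. Label its neighbors $v_1,\dots,v_4$ cyclically, and let $f_i$ be the edge $v_iv_{i+1}$. Suppose that $e_{f_1}\geq2$. In \eqref{eq product}, choose $Q_{f_1}$ in one factor and $P_f$ in all the others. This gives a term of $\Xi$ with
\[n_{v_3}=n_{v_4}=-1,\qquad h_w\leq0.\]
Flips at $v_3$ and $v_4$ preserve these conditions, and we use them to arrange $k_{f_2}=k_{f_4}=1$. Since $n_w\geq-1$, this forces $n_w=-1$ and $(k_{f_1},\dots,k_{f_4})=(0,1,0,1)$.

Now flip at $w$. No power of an $X_z$ changes, and we obtain $(1,0,1,0)$. Then flip at $v_3$ and $v_4$ to obtain $(1,1,1,1)$. As $h_w\leq0$, the resulting term of $\Xi$ has $n_w\leq-2$, a contradiction.

\smallskip
\emph{Step 2. All of $\sV$ has the same owner.}

Let $(T,D)$ be frustrated and let $v\in\sV$. By \eqref{eq bound}, both $n_v(T)$ and $n_v(D)$ are minimal among the terms of $\tau$ and of $\pi'$, respectively. Exactly one of them is negative, and we say that the corresponding representation \emph{owns} $v$. This does not depend on the frustrated pair. By Lemma \ref{lem flip}, we can flip the owner's term at $v$ and obtain another frustrated pair.

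Suppose that an edge $f\in\sE$ has one end owned by $\tau$ and the other by $\pi'$. By flipping at the ends we can make both $k_f(T)$ and $k_f(D)$ odd, contrary to Step 1. Since the graph is connected, one representation owns all of $\sV$. The same argument shows that in any frustrated pair the term of the other representation has $k_f=0$ for all $f\in\sE$.

\smallskip
\emph{Step 3. The owner is not $\tau$.}

Suppose that it is. In every frustrated pair, $k_f=k_f(T)$ lies in $\{0,\pm1\}$ for $f\in\sE$. So if an edge at $v$ has $k_f=\pm1$, then the flip at $v$ must be the shift by $\mp1$.

Let $v_1,\dots,v_4$ be the corners of the central square, with edges $f_i=v_iv_{i+1}$. Since $h_o$ is odd, an odd number of the $k_{f_i}$ are non-zero. After at most one flip and a relabeling, $(k_{f_1},\dots,k_{f_4})=(\varepsilon,0,0,0)$ with $\varepsilon=\pm1$. Flip successively at $v_2,v_3,v_4,v_1$. The shifts are forced to be $-\varepsilon,\varepsilon,-\varepsilon,\varepsilon$, and we obtain
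\[(\varepsilon,0,0,0)\to(0,-\varepsilon,0,0)\to(0,0,\varepsilon,0)\to(0,0,0,-\varepsilon)\to(\varepsilon,0,0,0).\]
The central square is back in its original state. But for an edge $f\in\sE$ joining $v_2$ to a site outside the central square, $k_f$ has changed by $-\varepsilon$. After three such rounds it has changed by $3$, contrary to Step 1.

\smallskip
\emph{Step 4. Conclusion.}

Let $(T,D)$ be frustrated. We now know that $\pi'$ owns $\sV$, so $n_v(D)=-1$ for $v\in\sV$ by Proposition \ref{prop denominators}. Also $k_f(T)=0$ on $\sE$, so $h_w(T)=2n_w(T)$ for $w\in\sW\cup\{o\}$. In particular $h_o(D)$ is odd. It remains to show that $n_w(T)\geq0$ for $w\in\sW$, since then $h_w(D)\leq2$.

By flipping $D$ at neighbors of $w$, we can reach a frustrated pair $(T,D')$ in which at least three faces of $w$ have $e_f=1$. As $h_w\leq2$, this pair has $n_w=-1$. By \eqref{eq bound}, $n_w(T)$ is minimal among the terms of $\tau$.

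If $n_w(T)$ were negative, some flip $T'$ of $T$ at $w$ would be a term of $\tau$. The four faces of $w$ have $k_f(T)=0$, so $n_v(T')<n_v(T)$ for each neighbor $v$ of $w$. The pair $(T',D')$ would then violate \eqref{eq bound}. Hence $n_w(T)\geq0$, and $D$ is frustrated.
\end{proof}

\subsection{Proof of the main theorem}

\begin{cor}\label{cor not cs}
In the bad model, a frustrated representation is not of Arthur type and does not lie in $\Pcs(G_n)$.
\end{cor}

\begin{proof}
By Theorem \ref{thm Arthur}(2), a small representation of Arthur type in the bad model is a product of $X_v$'s. Its only term has no denominator, so it is not frustrated.

Suppose that a frustrated representation is a subquotient of $I(z)$ as in Definition \ref{def cs}. The inducing data are small, by uniqueness of the cuspidal support. All subquotients of $I(z)$ are unitary by Proposition \ref{prop top}(1). Proposition \ref{prop key} then shows that $\pi_A$ is frustrated, which we have just excluded.
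\end{proof}

\begin{thm}\label{thm isolated}
Let $\pi$ be a frustrated unitary representation of least corank. Then $\pi$ is isolated in the unitary dual, in both models.
\end{thm}

\begin{proof}
Suppose that $\pi$ is not isolated in one of the models. By Proposition \ref{prop top}(1) and (2), it is a subquotient of some $\tau_1\times\dots\times\tau_l\rtimes\pi''$ all of whose irreducible subquotients are unitary. Moreover,
\[\tau_1\nu^{s_1}\times\dots\times\tau_l\nu^{s_l}\rtimes\pi''\]
is irreducible and unitary for some non-zero $s\in\C^l$, which we may take as close to $0$ as we like. The $\tau_i$ and $\pi''$ are small, by uniqueness of the cuspidal support. Put
\[\tau=\prod_{s_i\neq0}\tau_i,\qquad \pi'=\Big(\prod_{s_i=0}\tau_i\Big)\rtimes\pi'',\]
where the products are parabolic inductions. Then $\pi'$ is irreducible and has smaller corank than $\pi$. Also $\tau\rtimes\pi'$ has the same subquotients as $\tau_1\times\dots\times\tau_l\rtimes\pi''$.

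By Proposition \ref{prop top}(3), the irreducible representation
\[\Big(\prod_{s_i\in\R\setminus\{0\}}\tau_i\nu^{s_i}\Big)\rtimes\pi'\]
is unitary. Its exponents lie in $(-\frac{17}2,\frac{17}2)$, so we may regard it in the good model. There its good parity part is $\pi'$. So $\pi'$ is unitary by Theorem \ref{thm Arthur}(3) and (1).

Proposition \ref{prop key} now shows that $\pi'$ is frustrated. This contradicts the choice of $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}(2) and (3)]
By Lemma \ref{lem exists}, the representation $\pi$ of Theorem \ref{thm isolated} exists and has corank $r$ with $1\leq r\leq126$. By Theorem \ref{thm Hecke}, $r$ depends only on $\Lambda$. For $n\geq198$ we have $m=n-r\geq72$, so $\sigma_{8,m}$ is defined and $\pi$ is a representation of $G_n$.

If we choose $\Lambda$ so that $G_n$ is the bad model, Corollary \ref{cor not cs} gives Part (2). For the other choice of $\Lambda$, the representation $\pi$ is of good parity and its exponents are smaller than $\alpha$. So it is not of critical type, which gives Part (3).
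\end{proof}

\begin{cor}\label{cor question}
In the good model, the representation $\pi_0$ of Lemma \ref{lem exists} is of Arthur type and not of critical type, but it is not of the form $\tau\rtimes\sigma$.
\end{cor}

\begin{proof}
If $\pi_0=\tau\rtimes\sigma$, then $\sigma$ would be frustrated by Proposition \ref{prop key}. But its only term is $1$.
\end{proof}

\end{document}
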